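\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}{Claim}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\alabel}{\upshape(\alph*)}

\begin{document}

\title{Universality for spanning trees of moderate growth in expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $n$-vertex graph is a $C$-expander if sets of fewer than $n/2C$ vertices expand by a factor of $C$, and any two disjoint sets of at least $n/2C$ vertices are joined by an edge. Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov proved that $C$-expanders are Hamiltonian once $C$ is a large constant. We show that constant expansion also forces a wide class of bounded degree spanning trees, with no restriction on the number of leaves. The class contains all trees of polynomial growth, hence all bounded degree trees of bounded pathwidth, and all bounded degree trees whose maximal bare paths have equal length. For these trees this answers a question of Alon, Krivelevich and Sudakov, and it does so without any assumption on degrees or eigenvalues.
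\end{abstract}

\maketitle

\section{Introduction}

A central aim of extremal graph theory is to find simple conditions that force a graph to contain a given spanning subgraph. Spanning trees of bounded degree are a standard test case. In random graphs they are well understood: Montgomery~\cite{Mon19} showed that $G(n,C\log n/n)$ asymptotically almost surely contains all of them at once, and Cohen Antonir, Lichev and Zhukovskii~\cite{CLZ} showed that $C$ need not depend on the degree bound.

In the randomly perturbed model of Bohman, Frieze and Martin~\cite{BFM}, random edges are added to a graph of minimum degree at least $\alpha n$. Krivelevich, Kwan and Sudakov~\cite{KKS} proved that $O(n)$ random edges then produce any one bounded degree spanning tree. B\"ottcher, Han, Kohayakawa, Montgomery, Parczyk and Person~\cite{BHKMPP} proved that they produce all such trees simultaneously. Their argument is deterministic: the random edges may be replaced by a sparse graph in which any two sets of $\varepsilon n$ vertices are well connected (see also~\cite{HHP}). This leads one to ask whether the dense graph is needed at all, or whether expansion alone is enough.

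Following~\cite{DMMPS}, call a graph $G$ on $n\ge3$ vertices a \emph{$C$-expander} if every set $X$ of fewer than $n/2C$ vertices has at least $C|X|$ neighbours outside $X$, and there is an edge between any two disjoint sets of at least $n/2C$ vertices. The host graphs of~\cite{BHKMPP} are $C$-expanders when $\alpha/\varepsilon$ is large, and so are $(n,d,\lambda)$-graphs when $d/\lambda$ is large.

By work of Friedman and Pippenger~\cite{FP} and Haxell~\cite{Hax}, constant expansion forces all almost spanning trees of bounded degree. In 2007 Alon, Krivelevich and Sudakov~\cite{AKS} asked whether a constant ratio $d/\lambda$ forces all spanning ones. Johannsen, Krivelevich and Samotij~\cite{JKS} studied this problem for combinatorial expanders and showed that polynomial expansion suffices. Han and Yang~\cite{HY} reduced the required expansion to $\Delta^{5\sqrt{\log n}}$ for trees of maximum degree~$\Delta$. For $(n,d,\lambda)$-graphs, Hyde, Morrison, M\"uyesser and Pavez-Sign\'e~\cite{HMMP} showed that $d/\lambda\ge C\log^3n$ is enough.

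With constant expansion, the results we know of lie at two extremes. Trees with linearly many leaves embed in $(n,d,\lambda)$-graphs with $d/\lambda\ge C$, as shown by Pavez-Sign\'e~\cite{PS}. Spanning paths exist in $C$-expanders, by the theorem of Dragani\'c, Montgomery, Munh\'a Correia, Pokrovskiy and Sudakov~\cite{DMMPS} that such graphs are Hamiltonian. Between these extremes are trees such as a caterpillar with $n/\log\log n$ irregularly spaced leaves, or a binary tree with each edge subdivided $\log\log n$ times. They have too few leaves for a final matching argument, and their bare paths are too short to join prescribed pairs of vertices. (A path in a tree is \emph{bare} if its internal vertices have degree two.) Our result covers this whole range of leaf numbers.

\begin{thm}\label{thm:main}
For every $A$ there is a constant $C$ such that every $n$-vertex $C$-expander contains each $n$-vertex tree $T$ that has maximum degree at most $A$ and satisfies one of the following.
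\begin{enumerate}[label=\alabel]
\item For every $r$, each ball of radius $r$ in $T$ has at most $A2^{r^{1/100}}$ vertices.
\item All maximal bare paths of $T$ have the same length.
\item $T$ has at least $n/A$ leaves.
\end{enumerate}
\end{thm}

Part (a) includes all trees of polynomial growth. Among these are the bounded degree trees of bounded pathwidth, such as caterpillars, combs and spiders. All three parts follow from a single statement, Theorem~\ref{thm:tech}. We do not prove that $C$-expanders contain \emph{all} bounded degree spanning trees; Section~\ref{sec:conclusion} describes the trees that remain.

The main new tool is Lemma~\ref{lem:link}. The definition of a $C$-expander says nothing about the edges between sets of density $2^{-L}$ when $L$ is large. The lemma shows that any two such sets can still be joined by an expanding system of short paths, at a cost polynomial in $L$ and independent of $n$. This lets us run an iterative absorption argument, in the spirit of~\cite{KKO}, at densities far below $1/C$. The proof is self-contained and does not use the Hamiltonicity theorem of~\cite{DMMPS}.

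\section{Notation, main technical result, and proof overview}

Logarithms are to base $2$, and we omit floors and ceilings where they do not matter. We write $\Gamma(X)$ for the set of vertices of $G$ with a neighbour in $X$, and $|F|$ for the number of vertices of a graph $F$. A path may consist of a single vertex.

\begin{thm}[Main technical result]\label{thm:tech}
For every integer $a\ge1$ there is a constant $C$ such that the following holds. Let $G$ be a $C$-expander on $n$ vertices and let $T$ be a tree with $n$ vertices and $n/\ell$ leaves. Suppose that, for every $r\ge1$, each ball of radius $r$ in $T$ has at most
\begin{equation}\label{eq:growth}
f(r):=2^{a\left(r^{1/100}+r/\log^{100}(2\ell)\right)}
\end{equation}
vertices. Then $G$ contains a copy of $T$.
\end{thm}

Until the end of Section~\ref{sec:tech} we fix $a$, $G$ and $T$ as in this theorem. Then $T$ has maximum degree at most $\Delta:=4^a$. Put $b:=\Delta^{400}$ and $D:=b+100\Delta^2$, and choose constants
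\[
D\ll L_0\ll h\ll \ell_0\ll C_1\ll C,
\]
each large in terms of the previous ones. Exponents written as $O(1)$ are absolute. If $n\le 2C$ then $G$ is complete, so we may assume that $n$ is large in terms of $C_1$. Put $m:=n/C_1$ and $\Lambda:=n^{1/1000}$. We use only the following two properties of $G$.
\begin{enumerate}[label=(E\arabic*)]
\item There is an edge between any two disjoint sets of at least $m$ vertices.
\item Every set $X$ satisfies $|\Gamma(X)|\ge\min\{C_1|X|,n/2\}$.
\end{enumerate}
By (E1), if $|X|\ge m$ then $\Gamma(X)$ misses at most $2m$ vertices.

\subsection{Proof overview}
An expander may have girth of order $\log n$, so we cannot finish an embedding by bounded local changes as in~\cite{BHKMPP}. Instead we shrink the set of uncovered vertices in many rounds.

At the start, Hall's theorem partitions a linear part of $G$ into paths of constant length, whose ends lie in a small set chosen in advance. A \emph{router} (Lemma~\ref{lem:router}) is a sparse subgraph attached to this set. However the ends are paired up, the router embeds a prescribed part of $T$ so that all the paths are used inside bare paths of $T$. It uses only some of its own vertices to do so. An \emph{absorber} (Lemma~\ref{lem:absorber}) then partitions the unused vertices of the router, together with its own vertices, into new paths. Their ends lie in a known set of half the previous size. A second router uses these paths, and so on.

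If the set of ends has density $2^{-L}$, then the router and the absorber are larger than this set by a factor of $2^{O(\sqrt L)}$, and the paths have length $2^{O(\sqrt L)}$. So the sizes decrease geometrically, and the bare paths of $T$ remain long enough until the density is about $\ell^{-4}$. At that point the leaves of $T$ can absorb what is left. If $\ell$ is very large we stop earlier and use one long bare path instead.

\section{Auxiliary lemmas}

\subsection{Growing subgraphs in an expander}\label{sec:grow}
Call a set $M$ a \emph{matchmaker} if $|\Gamma(X)\cap M|\ge D|X|$ whenever $|X|\le m$. Sets of this kind were introduced by Glebov, Johannsen and Krivelevich; see~\cite{Mon19}.

\begin{lem}\label{lem:matchmaker}
The graph $G$ contains $h+1$ disjoint matchmakers of size at most $h^3Dm$. If two disjoint sets of equal size each contain a matchmaker, then there is a perfect matching between them.
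\end{lem}

\begin{proof}
Put $k=h+1$ and take disjoint sets $W_1,\dots,W_k$ of size $10k^2Dm$. We maintain disjoint sets $B_1,\dots,B_k$ of size less than $m$, initially empty, with union $B$. We also maintain a set $S$ consisting of $kD$ neighbours assigned to each vertex of $B$, all distinct, such that $|\Gamma(B_i)\cap(W_i\setminus S)|\le D|B_i|$ for all $i$.

Suppose that a nonempty set $X$, disjoint from $B$ and of size at most $m$, has $|\Gamma(X)\cap(W_i\setminus S)|\le D|X|$. Add $X$ to $B_i$. We still have $|B_i|<m$, since otherwise $B_i$ would have at least $|W_i|-2m-|S|>2Dm$ neighbours in $W_i\setminus S$. By (E2) and Hall's theorem the assignment can be extended to the new set $B$. If we extend it along augmenting paths then $S$ only grows, so the inequalities persist.

When no such $X$ remains, split $S$ into sets $S_1,\dots,S_k$, each containing $D$ of the neighbours assigned to each vertex of $B$. The sets $(W_i\setminus S)\cup S_i$ are matchmakers: a set $X$ of size at most $m$ has at least $D|X\setminus B|$ neighbours in the first part and at least $D|X\cap B|$ in the second.

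For the second statement, let the two sets be $V_1$ and $V_2$. If Hall's condition fails, there are $X_i\subseteq V_i$ with no edges between them and $|X_1|+|X_2|>|V_1|$. By (E1) one of them, say $X_1$, has size less than $m$. Then $X_1$ has at least $|X_1|$ neighbours in $V_2$, a contradiction.
\end{proof}

A bipartite graph $H$ with classes $X$ and $Y$ is \emph{$(\theta,\kappa)$-good} if
\begin{enumerate}[label=(H\arabic*)]
\item $|N_H(S)|\ge|S|$ for all $S\subseteq X$ with $|S|\le2\theta$, and
\item $|N_H(S)|\ge|S|+\kappa$ for all $S\subseteq X$ with $\theta\le|S|\le2\theta$.
\end{enumerate}
The next lemma is a form of the online matching argument of Feldman, Friedman and Pippenger~\cite{FFP}.

\begin{lem}\label{lem:online}
Let $H$ be $(\theta,\kappa)$-good with $\kappa\ge1$.
\begin{enumerate}[label=\alabel]
\item Every $x\in X$ has a neighbour $y$ such that $H-x-y$ is $(\theta,\kappa-1)$-good.
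\item For all but fewer than $\theta$ vertices $y\in Y$, the graph $H-y$ is $(\theta,\kappa-1)$-good. Each remaining $y$ has a neighbour $x$ such that $H-x-y$ is $(\theta,\kappa-1)$-good.
\end{enumerate}
Moreover, if $xy$ is an edge of any bipartite graph $H$ and $H-x-y$ satisfies {\upshape(H1)}, then so does $H$.
\end{lem}

\begin{proof}
Only (H1) needs checking. Call $S$ \emph{tight} if $|N_H(S)|=|S|\le2\theta$. Tight sets have size less than $\theta$ by (H2). By submodularity of $|N_H(\cdot)|$ and (H1), the union of two tight sets is tight. So there is a largest tight set $S^*$, and it has a perfect matching $\mu$ onto $N_H(S^*)$.

Deleting a vertex $y\notin N_H(S^*)$ preserves (H1). So does deleting both ends of an edge $x\mu(x)$, because a tight set $S$ avoiding $x$ has neighbourhood $\mu(S)$. This proves (b), and (a) for $x\in S^*$. If $x\notin S^*$ then $S^*\cup\{x\}$ is not tight, so $x$ has a neighbour outside $N_H(S^*)$. For the last statement, if $x\in S$ then $N_H(S)$ contains $y$ and $N_{H-x-y}(S\setminus\{x\})$.
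\end{proof}

We now set up a version of the rollback method of~\cite{FP,Mon19,DKN}. Fix a set $W$ of at least $0.9n$ vertices that contains a matchmaker; it is specified in Section~\ref{sec:tech}. Give every vertex $v$ of $G$ a set of $D$ \emph{ports}, and let $H_0$ be the bipartite graph joining each port of $v$ to $\Gamma(v)\cap W$. A set of ports belonging to at most $m$ vertices satisfies Hall's condition, and a set belonging to at least $m$ vertices has at least $|W|-2m$ neighbours. Hence $H_0$ is $(Dm,|W|-4Dm)$-good.

Call a matching in $H_0$ \emph{admissible} if deleting its vertices preserves (H1). We always maintain an admissible matching, and we call its vertices in $W$ \emph{created}. By Lemma~\ref{lem:online}, while fewer than $|W|-4Dm$ vertices are created, we can use any free port of a vertex to create a new neighbour of that vertex. In particular we can grow trees. We can also create any number of new vertices, each from a port of the previous one.

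Subsets of admissible matchings are admissible. So we may \emph{release} created vertices, which frees the ports used to create them. It also follows that
\begin{itemize}
\item[(M)] a subgraph that can be created now could also have been created at any earlier moment at which its attachment vertices were present, provided that the matching at that moment is contained in the present one.
\end{itemize}

Vertices to which we attach something are always created or outside $W$. No vertex will ever need more than $D$ ports at once. Except in Case~1 of Section~\ref{sec:tech}, each structure below has at most $n/100$ vertices, and at most $2n/3$ vertices are kept in total. The temporary vertices used in the proofs then number at most $n/10$, so there is always room.

We need our constructions in two versions. In the \emph{plain} version a \emph{node} $v$ is a vertex, and $v^-=v^+=v$. In the \emph{paired} version a node $v$ is an edge $v^-v^+$ of $G$, although a given single vertex may also serve as the first or last node of a path. In both versions an \emph{arc} from $u$ to $v$ is an edge $u^+v^-$ of $G$. We can create a new out-neighbour or in-neighbour of any node, by creating one or two vertices. By (E1) there is an arc from any set of $m$ nodes to any disjoint set of $m$ nodes. Paths of nodes are directed, and their length is their number of arcs. Lemma~\ref{lem:connect} and all of Section~\ref{sec:links} hold in both versions.

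\begin{lem}\label{lem:connect}
Let $X$ and $X'$ be disjoint sets of nodes with $|X|\le|X'|$ and $|X|\le n/100$.
\begin{enumerate}[label=\alabel]
\item If $x\ge1$ and $p\ge2\log_b(n/x)+3$, then we can join all but fewer than $x$ nodes of $X$ to distinct nodes of $X'$ by disjoint new paths of length $p$.
\item We can join all nodes of $X$ to distinct nodes of $X'$ by disjoint new paths, of which the $i$th longest has length at most $\log(n/i)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) While at least $x$ nodes of $X$ are unjoined, choose $x'=\min\{x,m\}$ unjoined nodes on each side. Let $d\ge0$ be least with $x'b^d\ge m$, so that $p\ge2d+3$. From each chosen node grow a path followed by a complete $b$-ary tree of depth $d$, directed away from $X$ and towards $X'$. Choose the path lengths so that the depths on the two sides add up to $p-1$. By (E1) there is an arc between the two sets of leaves. Keep the resulting path and release the rest.

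(b) Apply (a) with $x$ running down through the powers of two, each time with the least allowed $p$. The $i$th longest path is made in a round with $x\ge i/2$.
\end{proof}

\subsection{Splitting the tree}

\begin{lem}\label{lem:pins}
Let $T'$ be a tree on at most $n$ vertices and let $\Lambda\le\sigma<|T'|$. There is a set $\Pi$ of at most $6\Lambda n/\sigma$ vertices, containing any two prescribed vertices, such that each component of $T'-\Pi$ has at most $\sigma$ vertices and has either one neighbour in $\Pi$, or two neighbours in $\Pi$ at distance more than $\Lambda$ from each other.
\end{lem}

\begin{proof}
Root the tree, and repeatedly select a deepest vertex whose subtree has more than $\sigma$ vertices and cut off that subtree. Let $\Pi_0$ consist of the selected vertices and the two prescribed ones, so $|\Pi_0|\le3n/\sigma$. The smallest subtree containing $\Pi_0$ is split by $\Pi_0$ and its own branch vertices into fewer than $2|\Pi_0|$ paths. Let $\Pi$ consist of the ends of these paths and all vertices of those of length at most $\Lambda$.
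\end{proof}

We call the vertices of $\Pi$ \emph{pins}. They will be embedded first, and we identify them with their images. A \emph{pinned forest} is a union of components of $T'-\Pi$, and its embeddings must extend the embedding of the pins. For each component we choose a \emph{first pin} among its neighbours, and root the component at the vertex adjacent to that pin. If there is a second pin, the path between the two pins is the \emph{spine} of the component. Any component can be embedded onto newly created vertices: embed the spine by Lemma~\ref{lem:connect}(a) with $x=1$, and grow the rest.

A \emph{parent} is a vertex of a component that has a child in that component which is a leaf of $T$. To \emph{defer} a leaf is to leave it unembedded for now. The next lemma is a variant of a covering lemma of Montgomery~\cite{Mon19}. Its proof introduces a way of trying and skipping that we use again in Lemma~\ref{lem:router}.

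\begin{lem}\label{lem:cover}
Let $X$ be a set of at most $n/h$ vertices not yet used by the embedding. Let $F$ be a pinned forest with at least $|X|^{0.98}n^{0.02}+n^{1/4}$ parents, in which each component has at most $n^{1/5}$ vertices and at least $n^{1/20}$ parents. Then we can embed $F$, with $|X|$ leaves deferred, onto $X$ and newly created vertices, so that the parents of the deferred leaves are distinct and are mapped onto $X$.
\end{lem}

\begin{proof}
For each power of two $x\le|X|$ set aside a union $F_x$ of components with at least $Kx(n/x)^{1/100}$ parents, where $K$ is large in terms of $\Delta$ only. There are enough parents to choose the $F_x$ disjoint. We embed these forests in decreasing order of $x$, and show that fewer than $x$ vertices of $X$ are uncovered after $F_x$ is embedded. The rest of $F$ is then embedded in any way.

Fix $x$, so fewer than $2x$ vertices of $X$ are uncovered, and put $\lambda=\lceil2\log_b(n/x)\rceil+3$. Call the last $\Lambda$ internal vertices of each spine its \emph{closing segment}. We process the vertices of $F_x$ from the top down. Suppose that we reach an embedded vertex $u$ while at least $x$ vertices of $X$ are uncovered. Suppose also that there is a parent $w$ at distance $\lambda$ below $u$, such that the path from $u$ to $w$ avoids the closing segments and is unembedded apart from $u$. Then we \emph{try} $u$, as follows. If we can create a path of length $\lambda$ from the image of $u$ to an uncovered vertex of $X$, we map the path from $u$ to $w$ onto it and defer a leaf at $w$. Otherwise the try \emph{fails}. In every case we then embed the remaining children of $u$ onto new vertices, except that a closing segment is embedded all at once by Lemma~\ref{lem:connect}(a).

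Fewer than $x$ tries fail. Indeed, at the $x$th failure Lemma~\ref{lem:connect}(a) would give a path of length $\lambda$ from one of the failed vertices to an uncovered vertex of $X$. By (M), that try would have succeeded.

Suppose that at least $x$ vertices of $X$ remain uncovered at the end. Call a vertex \emph{special} if it is a root, was tried, lies on the path of a successful try, or lies on a closing segment. Every parent $w$ is at most $\lambda$ steps below a special vertex, since otherwise its ancestor at distance $\lambda$ would have been tried. If $F_x$ has $c$ components, it therefore has at most
\[
(2c\Lambda+5x\lambda)\Delta^{\lambda+1}\le(2c\Lambda+5x\lambda)\Delta^5(n/x)^{1/200}
\]
parents. The term involving $c$ is less than half the number of parents, so this contradicts the choice of $K$.
\end{proof}

\subsection{Links, concentrators and gates}\label{sec:links}
An integer $L$ is \emph{suitable for $N$} if $N\ge n^{1/100}$ and $\max\{L_0,\log(n/N)\}\le L\le10\log n$.

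A \emph{link} of length $p$ from a set of nodes $X$ to a set of nodes $X'$ is a bipartite graph $H$ with classes $X$ and $X'$, together with a path of length $p$ from $x$ to $x'$ for each edge $xx'$ of $H$. We require that the internal nodes of these paths are created for the link, and that disjoint edges of $H$ have disjoint paths.

\begin{lem}\label{lem:link}
Let $X$ and $X'$ be disjoint sets of $N$ nodes, let $L$ be suitable for $N$, and put $\gamma=L^{-5}$. We can create a link $H$ of length $2L+3$ from $X$ to $X'$, with at most $L^7N$ nodes, such that $H$ has a matching of size at least $(1-\gamma/10)N$ and
\[
|N_H(S)|\ge|S|+\gamma N\qquad\text{for all $S\subseteq X$ with $N/100\le|S|\le99N/100$.}
\]
\end{lem}

We grow large trees from all the nodes, and then keep a small random sample of their leaves. If many leaves have high degree across a given cut, a uniform sample of leaves contains edges across it. For the other cuts we find a single distribution on edges that crosses each of them with reasonable probability. The argument for this is related to the logarithmic dependence on the degree in Cheeger inequalities for vertex expansion; see~\cite{KLT}.

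\begin{proof}
By Lemma~\ref{lem:connect}(a), join all but $\gamma N/10$ nodes of $X$ to $X'$ by paths of length $2L+3$. Extend this matching to a bijection $\varphi\colon X\to X'$. Choose $M=2^d$ such that $\nu:=MN$ lies between $n/1000$ and $n/500$. Then $d\le L$. From each node of $X$ grow an out-tree, and from each node of $X'$ an in-tree, consisting of a path of length $L+1-d$ followed by a complete binary tree of depth $d$.

For $S\subseteq X$, let $P(S)$ be the set of leaves of the trees at $S$, and let $P'(S)$ be the set of leaves of the trees at $\varphi(S)$. Put $P=P(X)$ and $P'=P'(X)$. In this proof an \emph{edge} is an arc from $P$ to $P'$, and neighbours are taken with respect to these edges. We will keep only the branches leading to certain selected leaves. The link consists of the matching above and all pairs whose trees are joined by an edge between selected leaves.

Put $\eta=L^{-4}$, and call $S$ a \emph{cut} if $N/100\le|S|\le99N/100$. It is enough to select at most $4L^5N$ leaves so that, for every cut $S$, at least $\eta N/2$ nodes of $\varphi(X\setminus S)$ have a neighbour in $S$ in the link.

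Call a cut $S$ \emph{sparse} if there are sets $D_S\subseteq P$ and $E_S\subseteq P'$, each of size at most $\eta\nu$, such that every leaf in $P(S)\setminus D_S$ has at most $M$ neighbours in $P'(X\setminus S)\setminus E_S$. Fix such sets, and call the edges between $P(S)\setminus D_S$ and $P'(X\setminus S)\setminus E_S$ \emph{light for $S$}. There are at most $\nu M$ of them. A \emph{test} is a pair $(S,F)$, where $S$ is a sparse cut and $F\subseteq X$ has size at most $\eta N$. An edge \emph{passes} this test if it goes from $P(S)$ to $P'(X\setminus(S\cup F))$.

\begin{claim}\label{cl:minimax}
For every probability distribution on tests, some edge passes a random test with probability at least $\eta$.
\end{claim}

Suppose not. Draw $j=L^3$ independent tests $(S_i,F_i)$, and let $g(x)$ be the number of indices $i$ with $x\in S_i$. Every cut separates at least a $1/60$ proportion of the ordered pairs of nodes of $X$. So at least a $1/120$ proportion of the pairs $(x,x')$ are separated by $S_1$ with probability at least $1/120$. For such a pair, $g(x)-g(x')$ is a sum of $j$ independent identically distributed variables with values in $\{-1,0,1\}$. These have either mean at least $1/500$ in absolute value or variance at least $1/200$. By Chebyshev's inequality or the Berry--Esseen theorem, respectively, $|g(x)-g(x')|\ge L$ with probability at least $1/2$.

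Hence, with probability at least $1/500$, more than a $1/500$ proportion of all pairs satisfy $|g(x)-g(x')|\ge L$. Suppose that this happens. Put $c=1/2000$, and let $X^+$ and $X^-$ be sets of $cN$ nodes with the largest and the smallest values of $g$. Some pair with $|g(x)-g(x')|\ge L$ avoids $X^+\cup X^-$. Therefore $g(x)-g(x')\ge L$ for all $x\in X^+$ and $x'\in X^-$.

Remove all the sets $D_{S_i}$, $E_{S_i}$ and $P'(F_i)$ from $P(X^+)$ and $P'(X^-)$. This removes at most $3j\eta\nu\le c\nu/2$ leaves. By (E1), at least $c\nu/4$ edges remain between the two sets. Each of these edges passes at least $L$ of the tests, and is light for the cuts of the tests it passes.

Now count the pairs $(i,e)$ such that $e$ is light for $S_i$ and passes at least $L-1$ of the other tests. We have shown that their expected number is at least $c\nu/2000$. On the other hand, conditioning on the $i$th test shows that it is at most
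\[
j\cdot\nu M\cdot(j\eta)^{L-1}\le\nu L^32^LL^{1-L}.
\]
This is a contradiction for large $L$, and Claim~\ref{cl:minimax} is proved.

By the minimax theorem there is a distribution on edges under which every test is passed with probability at least $\eta$. Select the ends of $L^5N$ independent edges from this distribution. Select also $L^5N$ independent uniform leaves from $P$, and as many from $P'$.

Let $S$ be a sparse cut. Expose the random edges one at a time, and let $F$ be the set of $x\notin S$ such that $\varphi(x)$ already has a neighbour in $S$. While $|F|\le\eta N$, the next edge enlarges $F$ with probability at least $\eta$. By a Chernoff bound, in the end $|F|>\eta N$ with probability at least $1-e^{-LN/20}$.

Let $S$ be a cut that is not sparse. Expose the uniform leaves of $P$ one at a time. Let $E$ be the set of leaves in $P'(X\setminus S)$ adjacent to a leaf of $P(S)$ exposed so far. While $|E|\le\eta\nu$, more than $\eta\nu$ leaves of $P(S)$ have more than $M$ neighbours in $P'(X\setminus S)\setminus E$. So the next leaf enlarges $E$ by more than $M$ with probability at least $\eta$. Thus in the end $|E|>\eta\nu$ with probability at least $1-e^{-LN/20}$. Given this, expose the uniform leaves of $P'$. While fewer than $\eta N/2$ trees contain an exposed leaf of $E$, the next leaf increases that number with probability at least $\eta/2$. So $\eta N/2$ trees are reached with probability at least $1-e^{-LN/20}$.

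A union bound over the at most $2^N$ cuts completes the proof.
\end{proof}

A \emph{concentrator} is a sequence of disjoint sets of nodes $V_r,\dots,V_0$, called \emph{layers}, with a link from each $V_i$ to $V_{i-1}$. The nodes of $V_r$ are its \emph{inputs} and $V_0$ is its \emph{hub}. It has \emph{capacity} $\kappa$ if each link is $(\theta_i,\kappa)$-good for some $\theta_i\ge|V_0|/10$. A \emph{channel} is a path from an input to the hub that follows one edge of each link. All channels have the same length. A family of disjoint channels is \emph{admissible} if deleting its nodes from the layers preserves (H1) in every link. Applying Lemma~\ref{lem:online} link by link gives the following.
\begin{enumerate}[label=(C\arabic*)]
\item Subfamilies of admissible families are admissible. An admissible family of fewer than $\kappa$ channels can be extended by a channel from any unused input.
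\item Any hub node can be deleted, together with at most one node from each other layer, so that the capacity drops by at most one.
\end{enumerate}
A \emph{stub} at a node $v$ is a path from $v$ to an input; different stubs go to different inputs. To make a \emph{request} through an unused stub is to extend it by a channel using (C1). We also call the resulting path a request. A \emph{reversed} concentrator is defined in the same way, with all arcs reversed.

\begin{lem}\label{lem:conc}
Let $Z$ be a set of nodes, let $L$ be suitable for $|Z|$, and let $N\ge|Z|$. We can create a concentrator with hub $Z$, at least $N$ inputs and capacity $|Z|/L^6$. It has at most $6L^6$ layers and at most $L^{13}N$ nodes, and its channels have length at most $15L^7$.
\end{lem}

\begin{proof}
We build the layers backwards from $V_0=Z$. Put $\gamma=L^{-5}$ and suppose that $V_{i-1}$ has been built and has size $N'$. Apply Lemma~\ref{lem:link} to a set of $N'$ new nodes and $V_{i-1}$. Let $X$ be the set of new nodes covered by the matching. The link from $X$ to $V_{i-1}$ is $(N'/10,\gamma N')$-good. By the first part of Lemma~\ref{lem:online}(b), we can delete a set $Q\subseteq V_{i-1}$ of size $\gamma N'/3$ from it while preserving (H1).

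Grow a path of length $2L+3$ backwards from each node of $Q$, and let $Q'$ be the set of first nodes of these paths. Put $V_i=X\cup Q'$. Its link consists of the link from $X$ to $V_{i-1}\setminus Q$ and the matching from $Q'$ to $Q$, so it satisfies (H1). A subset of $V_i$ of size between $N'/10$ and $N'/5$ has at least $N'/100$ nodes in $X$. Hence (H2) holds with $\kappa=2\gamma N'/3\ge|Z|/L^6$.

We have $(1+\gamma/5)N'\le|V_i|\le2N'$. So we reach a layer of size at least $N$ within $5L^6$ steps, and the remaining bounds follow by summing a geometric series.
\end{proof}

\begin{lem}\label{lem:gate}
Let $X$ and $X'$ be disjoint or equal sets of at most $N$ nodes. Let $\theta\le N$ and let $L$ be suitable for $\theta$. We can create at most $L^{O(1)}N^2/\theta$ nodes, and specify a family of \emph{gate paths} through them from $X$ to $X'$, all of the same length $t'\le L^8$, with the following property. Given any collection of disjoint gate paths, and disjoint sets $S\subseteq X$ and $S'\subseteq X'$ of at least $\theta$ nodes that avoid the collection, there is a gate path from $S$ to $S'$ disjoint from the collection.
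\end{lem}

We call this structure a \emph{gate} with \emph{threshold} $\theta$.

\begin{proof}
Create $L^{14}N/\theta$ disjoint \emph{units}. Each unit consists of a concentrator and a reversed concentrator, both with at least $N$ inputs and a hub of size $5\theta$. The first hub is joined to the second by a chain of $L^5$ links from Lemma~\ref{lem:link}.

Grow a binary out-tree from each node of $X$, with one leaf for each unit and all leaves at the same depth. For each unit, give all but $\theta/4$ of its leaves a stub of length $L$ into its first concentrator, using Lemma~\ref{lem:connect}(a). Treat $X'$ symmetrically. The gate paths are the paths from $X$ to $X'$ that pass through one unit. They have equal length, which is at most $L^8$.

Some unit is used by at most $w=\theta/L^{14}$ paths of the given collection. Delete their nodes from the layers of this unit. At least $3\theta/4$ of its inputs can be reached from $S$. By (H1), each link of the concentrator reduces this lower bound by at most $w$, so at least $\theta/2$ nodes of the first hub can be reached. Each link of the chain then increases the number of reachable nodes by at least $5\theta/L^5-w\ge4\theta/L^5$, until it is at least $0.99\cdot5\theta$, and the number does not fall below this value again. So $99\%$ of the second hub can be reached from $S$. By symmetry, at least $10\%$ of the second hub can reach $S'$. This gives the required path.
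\end{proof}

\subsection{Absorbers}
For the next two lemmas we use paired nodes. Suppose that a matching contains the edge $v^-v^+$ for every paired node $v$. To \emph{switch} along a path of nodes is to remove from the matching the edges $v^-v^+$ of the paired nodes on the path, and to add the arcs of the path.

\begin{lem}\label{lem:absorber}
Let $c$ be an absolute constant and let $n^{1/20}\le y\le6n/h$. Put $L=\lceil\log(n/y)\rceil$ and $\omega=2^{\sqrt L}$. Let $R$ be a set of at most $y\omega^c$ created vertices. We can enlarge $R$ by new vertices to a set $A$ of size at most $y\omega^{2c+4}$, and choose $Y\subseteq A\setminus R$ with $|Y|\le y/4$, such that the following holds. For every $U\subseteq R$, the set $A\setminus U$ can be partitioned into paths that have at most $\omega^{2c+4}$ vertices and have their ends in $Y$.
\end{lem}

\begin{proof}
By adding new vertices we may assume that $|R|=y\omega^c$. Split $R$ into $q=\omega^{2c+3}$ groups of size $N=y\omega^{-c-3}$. Put $\theta=N\omega^{-c-1}$, and note that $2L$ is suitable for $\theta$.

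For each group, create two neighbours $a_v$ and $b_v$ of each of its vertices $v$. In the paired version, create a gate with threshold $\theta$ from the vertices $a_v$ to the vertices $b_v$. Create also a concentrator with a stub at every $a_v$, and a reversed concentrator with a stub at every $b_v$, using Lemma~\ref{lem:connect}(b). Give both of them hubs of size $(2L)^6\theta$, so that they have capacity $\theta$.

The \emph{strands} of the group are the paths $a_vvb_v$ and the edges $z^+z^-$ of its paired nodes. We call $a_v$ and $z^+$ \emph{entries}, and $b_v$ and $z^-$ \emph{exits}. There are at most $w:=y/\omega$ strands, and by adding paired nodes we may assume that there are exactly $w$.

For each $i<q$, join all but $w/q$ of the exits of group $i$ to distinct entries of group $i+1$, by plain paths of length $L$. Call these paths \emph{threads}. Let $A$ be the set of vertices of all strands and threads. Let $Y$ consist of the entries and exits that lie on no thread, the entries of the hub nodes of the concentrators, and the exits of the hub nodes of the reversed concentrators. Then $|Y|\le4w+2q(2L)^6\theta\le y/4$, and $|A|\le qw(L+3)$.

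Let $U\subseteq R$. In each group, deleting $U$ leaves the vertices $a_v$ and $b_v$ with $v\in U$ without strands. Join these entries to these exits by disjoint gate paths until fewer than $\theta$ of each remain. Join the remaining ones to the hubs by requests. Switch along all these paths.

Now the entries and exits of each group are again matched to each other by edges and paths $a_vvb_v$, except for some hub entries and hub exits, which lie in $Y$. Together with the threads, this gives disjoint paths covering $A\setminus U$. Each path visits the groups in increasing order, so it has at most $q(L+3)$ vertices. Its ends lie in $Y$.
\end{proof}

The proof of the next lemma follows Pippenger's recursive construction of superconcentrators~\cite{Pip}.

\begin{lem}\label{lem:leaves}
Let $R$ be a set of created vertices with $n^{1/2}\le|R|\le n/h$, and let $u\le|R|$. We can create disjoint sets $P$ and $Q$ with
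\[
|P|=|Q|+|R|-u\le|R|\log^{O(1)}(n/|R|)
\]
such that, for every $U\subseteq R$ of size $u$, there is a perfect matching between $P$ and $Q\cup(R\setminus U)$.
\end{lem}

\begin{proof}
Create a neighbour $p_v$ of each $v\in R$, and let $X_0$ be the set of these neighbours. Let $X_0'$ be a set of $u$ new vertices. Put $N_i=|R|/2^i$ and $L_i=2\lceil\log(n/N_i)\rceil$. We work in the paired version.

While $N_i>n^{1/10}$, create a gate from $X_i$ to $X_i'$ with threshold $N_{i+1}/L_i^6$. Create also a concentrator with a stub at every node of $X_i$, and a reversed concentrator with a stub at every node of $X_i'$. Their hubs are new sets $X_{i+1}$ and $X'_{i+1}$ of size $N_{i+1}$.

When $N_i\le n^{1/10}$, grow a binary out-tree with $N_i$ leaves from each node of $X_i$, and a similar in-tree from each node of $X_i'$. Using Lemma~\ref{lem:connect}(a) with $x=1$, join every tree of the first kind to every tree of the second kind, by a separate path between separate leaves.

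By downward induction on $i$, any two subsets of $X_i$ and $X_i'$ of equal size can be completely joined by disjoint paths. Indeed, we join all but fewer than $N_{i+1}/L_i^6$ of their nodes through the gate, and send the others to the two hubs.

Let $P$ consist of $X_0$ and the vertices $z^+$ of all paired nodes $z$. Let $Q$ consist of $X_0'$ and the vertices $z^-$. The size bound follows by summing over $i$. Given $U$, start with the edges $z^+z^-$ and the edges $p_vv$ for $v\notin U$. Then switch along disjoint paths that join $\{p_v:v\in U\}$ to $X_0'$.
\end{proof}

The last absorber is built from the odd cycle gadget of Montgomery~\cite{Mon14}.

\begin{lem}\label{lem:path}
Let $R$ be a nonempty set of created vertices, let $v_1,v_2\notin R$ be distinct created vertices, and let $|R|\log^3n\le k\le n^{1/2}$. We can create a set $Q$ of $k$ vertices such that, for every $R'\subseteq R$, there is a path from $v_1$ to $v_2$ whose set of internal vertices is $Q\cup R'$.
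\end{lem}

\begin{proof}
Put $r=\lceil\log n\rceil$. For each $v\in R$, use Lemma~\ref{lem:connect}(a) to create a cycle $vc_1c_2\cdots c_{2r}$, and a path of length $r$ from $c_i$ to $c_{2r+2-i}$ for each $2\le i\le r$. These paths and the edges $c_1c_2,c_3c_4,\dots,c_{2r-1}c_{2r}$ form a path from $c_1$ to $c_{r+1}$ that covers the gadget except for $v$. If we use the other edges of the cycle instead, we get a path with the same ends that also covers $v$. Join the gadgets in series from $v_1$ to $v_2$, choosing the length of the last connection so that $|Q|=k$.
\end{proof}

\subsection{Routers}
From now on all nodes are plain. This subsection contains the only use of~\eqref{eq:growth} beyond the bound on the maximum degree.

\begin{lem}\label{lem:router}
There is an absolute constant $c$ such that the following holds. Let $n^{1/20}\le y\le6n/h$, and put
\[
L=\lceil\log(n/y)\rceil,\qquad\omega=2^{\sqrt L},\qquad\kappa=y\omega^5.
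\]
Suppose that $L\le\log^2(2\ell)$, and let $100\le s\le\min\{2^{2L},\Lambda/100\}$. Given a set $Y$ of at most $y$ vertices, we can create a set $R$ with $2\kappa\le|R|\le y\omega^c$ that has the following property. Suppose that
\begin{enumerate}[label=\upshape(R\arabic*)]
\item $F$ is a pinned forest whose pins lie in $Y$;
\item each component of $F$ has between $n^{1/100}$ and $y/\log n$ vertices, and at most a $1/s^2$ proportion of them have degree other than two in $T$;
\item $\cP$ is a family of disjoint paths in $G$ that avoid $R$ and the pins, have at most $s$ vertices each, and have their ends in $Y$;
\item $\kappa\le|F|-|V(\cP)|\le2\kappa$.
\end{enumerate}
Then $F$ has an embedding whose image is $V(\cP)\cup U$ for some $U\subseteq R$.
\end{lem}

\begin{proof}
Put $k=\lceil L^{1/4}\rceil$. For $1\le x\le y$ put
\[
\lambda(x)=L^{16}\log(n/x)\qquad\text{and}\qquad\Phi(x)=(n/x)^{1/\sqrt L}.
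\]
Since $L\le\log^2(2\ell)$, we have $\log f(r)\le a(r^{1/100}+r/L^{50})$. As $\log(n/x)\ge L-1$ and $L$ is large, this gives
\begin{equation}\label{eq:fbounds}
f(L^9)\le2^k\qquad\text{and}\qquad10\lambda(x)f(6\lambda(x))\le\Phi(x)\le n^{1/1000}.
\end{equation}
We call the vertices of $Y$ \emph{terminals}. To give a vertex several stubs, we first create one new neighbour for each stub and then apply Lemma~\ref{lem:connect} to these neighbours.

\smallskip\noindent\emph{The main network.}
Create sets $Z_1$ and $Z_2$ of sizes $\kappa\omega$ and $\kappa\omega^2$. Create a concentrator $\cC$ with hub $Z_1$, at least $\kappa\omega^3$ inputs and capacity $100\kappa$. Give each vertex of $Z_1\cup Z_2$ a set of $4\Delta$ stubs of length $L$ and $4\Delta$ stubs of length $L+1$, with at most $\kappa$ stubs missing in total.

While some vertex of $Z_1\cup Z_2$ has fewer than $2\Delta$ stubs of one of the two lengths, discard it. If it lies in $Z_1$, delete it using (C2), which destroys at most one further stub. Each discarded vertex has lost at least two stubs, so at most $\kappa$ vertices are discarded. Call the remaining vertices \emph{stations}, and let $Z$ be the set of stations in $Z_1$. The concentrator $\cC$ now has hub $Z$ and capacity $99\kappa$. Requests from stations have length $t$ or $t+1$, for some $t<L^8$.

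By Lemma~\ref{lem:connect}(b), give each terminal $\Delta$ stubs into $\cC$, so that the $i$th longest of these stubs has length at most $1+\log(n/i)$. Call a stub into $\cC$, or a request through it, \emph{$x$-slow} if the request has length more than $\lambda(x)$. There are fewer than $x$ such stubs, all at terminals, and their requests have total length at most $x\lambda(x)$.

Create a gate from $Z$ to $Z$ with threshold $\kappa$ and length $t'\le L^8$. All vertices created so far, other than those of $Z_1\cup Z_2$, are called \emph{main vertices}.

\smallskip\noindent\emph{Side branches.}
We must be able to embed the subtrees that hang from main vertices. Let $V_{k+1}$ be the set of main vertices. For $g=k,k-1,\dots,0$, create a concentrator $\cC_g$ with enough inputs, whose hub consists of $\kappa\omega$ stations of $Z_2$ not yet assigned to anything. Give each vertex of $V_{g+1}$ a set of $\Delta$ stubs of length $L$ into $\cC_g$, with fewer than $y/(k+1)$ stubs missing in total. Let $V_g$ be the set of vertices created in this step. Then $|V_g|\le L^{15}|V_{g+1}|$, and $L^{15(k+1)}\le\omega$. Each $\cC_g$ has capacity $100\kappa$. Fewer than $y$ vertices are missing a stub, and we call them \emph{deficient}.

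A \emph{fan of rank $g$} at a vertex $v$ is a new path of length $L$ from $v$ to a station of $Z_2$ that is assigned to this path alone, together with, if $g\ge1$, a set of $\Delta$ fans of rank $g-1$ at each internal vertex of the path. To \emph{equip} $v$ is to create $\Delta$ fans of rank $k$ at $v$. This takes at most $\sqrt\omega$ vertices and stations.

Among any $y$ vertices, some vertex can be equipped. To see this, build fans at all of them rank by rank, with fewer than $y/(k+1)$ paths missing at each rank, by Lemma~\ref{lem:connect}(a). Some vertex has no path missing, and we release everything else.

Now treat the deficient vertices one at a time. If a vertex can be equipped, equip it. Otherwise say that it \emph{fails}, create $4\Delta$ children of it, and treat them in the same way. By (M) and the previous paragraph, fewer than $y$ vertices ever fail. So the process stops, and it uses at most $y\omega$ vertices and stations.

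Put $d(v)=0$ if $v$ is equipped. Otherwise let $d(v)$ be one more than the $\Delta$th smallest value of $d$ among the children of $v$. Each deficient vertex $v$ is then the root of a tree of depth $d(v)$ in which every leaf is equipped and every other vertex has $\Delta$ children. We call this its \emph{spare tree}. By induction on $i$, if $d(v)>i$ then at least $(3\Delta)^i$ vertices at or below $v$ have failed. Hence at most $y/(3\Delta)^i$ spare trees have depth more than $i$. In particular, no spare tree has depth more than $\log n$. Call a spare tree \emph{$x$-deep} if its depth exceeds $i_x:=\lceil\log(n/x)\rceil$. The $x$-deep spare trees have at most
\[
\sum_{i\ge i_x}y(3\Delta)^{-i}\Delta^{i+2}\le2\Delta^2yx/n\le x
\]
vertices in total.

Let $R$ be the set of all vertices created and kept in this proof. It has the required size.

\smallskip\noindent\emph{Two ways of extending an embedding.}
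Let $F$ and $\cP$ satisfy (R1)--(R4). We call the paths of $\cP$ \emph{jobs}, and we fix a first vertex for each job. A vertex of $F$ that is embedded into $R$ is \emph{filler}. Every request that we keep will contain a filler vertex, and we check below that there are never more than $3\kappa$ filler vertices. So no capacity is exceeded.

\begin{claim}\label{cl:side}
Let $u$ be embedded at a main vertex, and let $v$ be an unembedded child of $u$. We can embed a subtree rooted at $v$ in such a way that each of its vertices with an unembedded child lies at a station and has no embedded child. Every downward path in this subtree has at most $L^{10}$ vertices outside spare trees, and passes through at most one spare tree.
\end{claim}

Suppose first that we meet no deficient vertex. Truncate the subtree below $u$ at depth $L^9$, and let the \emph{weight} of a vertex be the size of its subtree in the truncated tree. By~\eqref{eq:fbounds}, $v$ has weight at most $2^k$. Make a request from the image of $u$ into $\cC_k$. Map onto it the path that starts at $v$ and always moves to a heaviest child, until this path or the request ends.

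Any other child of a vertex placed in the interior of the request has at most half the weight of $v$. Treat it in the same way with $\cC_{k-1}$, and so on. Requests have length at most $L^8$, so we stay inside the truncated tree. A vertex treated with $\cC_g$ has weight at most $2^g$, so no side children arise in $\cC_0$.

If we meet a deficient vertex, we embed its remaining children and their descendants along its spare tree. Below the leaves of the spare tree we repeat the argument above, with new weights and with fans in place of requests. Fans contain no deficient vertices. This proves Claim~\ref{cl:side}.

A \emph{route} is a path that consists of consecutive requests in $\cC$, then a gate path, and then consecutive requests in $\cC$ traversed backwards. It is \emph{available} if its stubs are unused, its channels together with those already in use form an admissible family, and its gate path is disjoint from those already in use. By (C1), a route that is available now was available at all earlier times.

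\begin{claim}\label{cl:route}
Let $x\le y$ and $\lambda=\lambda(x)$. Let $X$ and $X'$ be disjoint sets of $x$ terminals or used stations, each with an unused stub into $\cC$ that is not $x$-slow. Suppose that each $v\in X$ is given a length $p(v)\ge3\lambda$, and that $\sum_vp(v)\le\kappa$. Then for some $v\in X$ there is an available route of length $p(v)$ from $v$ to $X'$.
\end{claim}

Let $d$ be least with $x2^d\ge\kappa$. Then $2t^2+2dt+t'\le\lambda$. Every integer that is at least $t^2$ is a sum of terms equal to $t$ or $t+1$. So from each vertex of $X'$ we can make consecutive requests of total length exactly $\lambda+t^2$. From each $v\in X$ we can make consecutive requests of total length exactly $p(v)-\lambda-t^2-2dt-t'$, since this is at least $\lambda+t^2$. From the end of each of these $2x$ paths, grow a complete binary tree of depth $d$ whose edges are requests of length $t$.

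This takes at most $20\kappa$ requests, and it gives two disjoint sets of at least $\kappa$ previously unused vertices of $Z$. The gate joins these two sets. Keep the resulting route and withdraw all the other new requests. This proves Claim~\ref{cl:route}.

\smallskip\noindent\emph{The embedding.}
A vertex $w$ of $F$ is a \emph{site} if it is the top of a downward path of $s$ vertices of $F$, all of degree two in $T$. By (R2), at most a $2/s$ proportion of the vertices of each component are not sites.

Let $x_1$ be the largest power of two that is at most $y/s$. Since $s\le2^{2L}$, we have $\Phi(x_1)\le\omega^4$. For each power of two $x<x_1$, set aside a minimal union $F_x$ of components with $|F_x|\ge40xs\Phi(x)$, keeping these unions disjoint. Their total size is at most $80y\omega^4+y\le\kappa/4$. Let $F_{x_1}$ be the rest of $F$.

We embed $F_{x_1},F_{x_1/2},\dots,F_1$ in turn. While we embed $F_x$ we write $\lambda=\lambda(x)$, and we say that \emph{stage $x$ is running} as long as at least $2x-1$ jobs are unused. We regard each root as a child of its first pin. Every embedded vertex with an unembedded child will lie at a terminal, a station or a main vertex. In each step we pick such a vertex $u$ and apply the first rule that fits.
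\begin{enumerate}[label=(S\arabic*)]
\item If $u$ lies at a main vertex, apply Claim~\ref{cl:side} to an unembedded child of $u$.
\item If $u$ is the last embedded vertex of a spine and is within distance $\Lambda$ of the second pin, embed the rest of the spine along a route, by Claim~\ref{cl:route} with $x=1$.
\item Suppose that the stage is running, and that $u$ lies at a station, has no embedded child and has not been tried. If there is a site $w$ between $3\lambda$ and $6\lambda$ steps below $u$, then we \emph{try} $u$ with one such site. That is, we look for an available route of length $\operatorname{dist}(u,w)$ from the image of $u$ to the first vertex of an unused job. If there is one, we map the path from $u$ to $w$ onto the route, and map the bare path starting at $w$ onto the job. Otherwise the try \emph{fails}.
\item Make a request into $\cC$ through an unused stub at the image of $u$. Map onto it a downward path starting at an unembedded child of $u$, until the request ends or the path cannot be continued.
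\end{enumerate}

One application of (S3) or (S4), followed if necessary by one of (S1), brings the last embedded vertex of a spine to a station or terminal, and advances it by less than $\Lambda/2$. So no step runs into a second pin, and (S2) is applied at a distance between $\Lambda/2$ and $\Lambda$ from that pin, as Claim~\ref{cl:route} requires. Each terminal uses at most $\Delta$ of its stubs, and each station uses at most $\Delta+1$.

Fewer than $x$ tries fail in stage $x$. Indeed, at the $x$th failure each of the failed stations still has an unused stub. At least $x$ of the unused jobs have a first vertex with no $x$-slow stub. Since $6x\lambda\le\kappa$, Claim~\ref{cl:route} gives an available route from a failed station to an unused job, of exactly the length that was wanted in that try. This route was available at the time of the try, a contradiction.

\begin{claim}\label{cl:count}
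Suppose that stage $x$ is running, that $q$ of its tries have succeeded, and that $F_x$ has $c_x$ components. Then at most $(q+x+c_x\Lambda)\Phi(x)$ sites of $F_x$ have been embedded as filler.
\end{claim}

Call a vertex of $F_x$ \emph{special} if it is a root, has been tried, or is embedded on a route, at the last vertex of a job, on an $x$-slow request or on an $x$-deep spare tree. There are at most $10\lambda(q+x+c_x\Lambda)$ special vertices. By~\eqref{eq:fbounds}, it is enough to show that every site $w$ embedded as filler is at most $6\lambda$ steps below a special vertex.

Suppose not, and consider the path of length $6\lambda$ going up from $w$. It meets no job, so all its vertices were embedded by (S1) and (S4). Each of these steps embeds at most $\lambda$ of its vertices. Going down the path, a step (S4) ends at a station or is followed by a step (S1), and a step (S1) ends at a station. So some ancestor $u$ of $w$, at distance between $3\lambda$ and $6\lambda$, was placed at a station with no embedded child. When $u$ was first picked, (S2) or (S3) applied. Thus $u$ is special, a contradiction. This proves Claim~\ref{cl:count}.

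We now count. There are at most $y$ jobs, so $|F|\le sy+2\kappa$. By (R2), $c_{x_1}\Lambda\omega^4\le|F|/s$. Hence, while stage $x_1$ is running, the number of filler vertices is at most
\[
\frac{2|F|}{s}+(2y+c_{x_1}\Lambda)\omega^4\le\frac{3|F|}{s}+2y\omega^4\le\frac\kappa2.
\]
By (R4) we have $|F_{x_1}|\ge|V(\cP)|+3\kappa/4$. So the stage stops running before $F_{x_1}$ is completely embedded. From then on the unused jobs have at most $2x_1s\le2y$ vertices, so by (R4) there are never more than $3\kappa$ filler vertices. This is the bound promised above.

Let $x<x_1$, and suppose that fewer than $4x$ jobs are unused when we begin to embed $F_x$. If the stage were still running at the end, Claim~\ref{cl:count} would give
\[
|F_x|/2\le4xs+(5x+c_x\Lambda)\Phi(x).
\]
But $c_x\Lambda\Phi(x)\le|F_x|/4$ by (R2) and~\eqref{eq:fbounds}, and $|F_x|\ge40xs\Phi(x)$. This is a contradiction. So fewer than $2x-1$ jobs are unused after $F_x$ is embedded. By induction, all jobs have been used once $F_1$ is embedded.
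\end{proof}

\section{Main technical result}\label{sec:tech}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Let $M_0,\dots,M_h$ be the matchmakers given by Lemma~\ref{lem:matchmaker}. We first choose the pins.

If $\ell\le n^{1/10}$, apply Lemma~\ref{lem:pins} to $T$ with $\sigma=n^{1/5}$. There are at most $n^{0.81}$ components, and $T$ has $n/\ell\ge n^{0.9}$ leaves. Call a component \emph{rich} if it has at least $n^{1/20}$ parents and these form at least a $1/(4\Delta\ell)$ proportion of its vertices. The rich components contain at least $n/(2\Delta\ell)$ parents. Let $F^*$ be a minimal union of rich components with at least $n/(400\Delta\ell)$ parents. Then $|F^*|\le n/50$.

If $\ell>n^{1/10}$, then $T$ has a bare path with exactly $n^{1/11}$ internal vertices; let its ends be $v_1$ and $v_2$. Replace this path by an edge, and apply Lemma~\ref{lem:pins} to the resulting tree with $\sigma=n^{1/30}$ and $v_1,v_2\in\Pi$. Let $F^*$ be empty.

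In each case below, once $W$ has been chosen we begin by embedding the forest $T[\Pi]$ onto created vertices.

\smallskip\noindent\emph{Case 1: $\ell\le\ell_0$.}
Let $W=V(G)\setminus(M_1\cup M_2)$. Embed $F^*$ by Lemma~\ref{lem:cover} with $X=M_1$. Embed all other components onto created vertices, deferring one leaf at each of their parents. At least $n/(4\Delta\ell_0)$ leaves are deferred, so there is room throughout. The images of the parents of the deferred leaves form a set containing $M_1$. The unused vertices form a set of the same size containing $M_2$. By Lemma~\ref{lem:matchmaker}, a perfect matching between these sets completes the embedding.

\smallskip\noindent\emph{Case 2: $\ell>\ell_0$.}
Put $y_j=6n/(2^jh)$. Let $J$ be the largest index with $y_J\ge n/\ell^4$ if $\ell\le n^{1/10}$, and the largest index with $y_J\ge n^{1/20}$ otherwise. For $0\le j\le J$, let $L_j$, $\omega_j$ and $\kappa_j$ be the parameters of Lemma~\ref{lem:router} for $y=y_j$, and let $c$ be the constant of that lemma. Put $s_0=h$, and $s_j=\omega_{j-1}^{2c+4}$ for $j\ge1$.

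We have $L_j\le11\log\ell$ and $\sigma\le y_j/\log n$. Since $\ell_0$ is large, it follows that
\[
L_j\le\log^2(2\ell),\qquad100\le s_j\le\min\{2^{2L_j},\Lambda/100\}\qquad\text{and}\qquad20s_j^2\le\ell.
\]
Since $h$ is large, $\sum_jy_j\omega_j^{2c+9}\le n/100$.

Choose a set $Y_0$ of size $3n/h$ that contains $M_1\cup M_h$ and avoids the other matchmakers. Let $W$ be the complement of $Y_0\cup M_1\cup\dots\cup M_h$.

Call a component \emph{smooth} if it has at least $n^{1/100}$ vertices and at most a $20/\ell$ proportion of them have degree other than two in $T$. At most $2n/\ell$ vertices of $T$ have degree other than two, and the components with fewer than $n^{1/100}$ vertices cover $o(n)$ vertices. So the smooth components cover at least $0.85n$ vertices. They satisfy (R2) for every $j\le J$.

Choose disjoint unions $F_0,F_1',\dots,F_J'$ of smooth components outside $F^*$, each minimal subject to
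\[
|F_0|\ge n/2\qquad\text{and}\qquad|F_j'|\ge y_{j-1}\omega_{j-1}^{2c+4}+2\kappa_j.
\]
The forest with index $j$ has at most $y_j/2$ pins.

\emph{Building the routers and absorbers.}
For $j=0,\dots,J$ in turn, apply Lemma~\ref{lem:router} with $y=y_j$ and $s=s_j$ to the union of $Y_j$ and the pins of the forest with index $j$. Call the resulting set $R_j$. If $j<J$, apply Lemma~\ref{lem:absorber} to $R_j$ with $y=y_j$. This gives $A_{j+1}\supseteq R_j$ and $Y_{j+1}$, with $|Y_{j+1}|\le y_{j+1}/2$. The sets $A_1,\dots,A_J$ and $R_J$ are pairwise disjoint.

Put $u_J=\kappa_J$. We now prepare the final absorption.

If $\ell\le n^{1/10}$, apply Lemma~\ref{lem:leaves} to $R_J$ and $u_J$, and obtain sets $P$ and $Q$. As $y_J\le2n/\ell^4$, we have $|P|\le n/\ell^3$. So we can embed $F^*$ by Lemma~\ref{lem:cover} with $X=P$, deferring $|P|$ leaves.

If $\ell>n^{1/10}$, then $|R_J|\le n^{1/19}$. Apply Lemma~\ref{lem:path} to $R_J$, $v_1$ and $v_2$ with $k=n^{1/11}-|R_J|+u_J$, and obtain a set $Q$. Defer the internal vertices of the chosen bare path.

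In both situations exactly $|Q|+|R_J|-u_J$ vertices of $T$ are deferred. For every $U\subseteq R_J$ of size $u_J$, they can be embedded onto $Q\cup(R_J\setminus U)$.

\emph{Fixing the sizes.}
For $j=J,J-1,\dots,1$, choose a union $F_j$ of components of $F_j'$ such that
\begin{equation}\label{eq:sizes}
u_{j-1}:=|A_j|+u_j-|F_j|
\end{equation}
lies between $\kappa_{j-1}$ and $2\kappa_{j-1}$. This is possible because $|F_j'|\ge|A_j|+u_j$, because $|A_j|\ge2\kappa_{j-1}$, and because components have at most $\sigma\le\kappa_{j-1}$ vertices. Embed all components outside $F^*\cup F_0\cup\dots\cup F_J$ onto newly created vertices.

Let $A_0$ be the set of vertices of $G$ that are not in the image of the embedding so far and lie outside $A_1\cup\dots\cup A_J\cup R_J\cup Q$. Then $A_0$ contains $V(G)\setminus W$, and $|A_0|\ge n/3$. Since $T$ and $G$ have the same number of vertices,
\[
\sum_{j=0}^J|F_j|=\sum_{j=0}^J|A_j|+u_J.
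\]
Together with~\eqref{eq:sizes}, this gives $|F_0|=|A_0|+u_0$.

\emph{Completing the embedding.}
Partition $A_0$ into $h$ sets of equal size and a remainder of fewer than $h$ vertices. Do this so that the $i$th set contains $M_i$, and so that the first set, the last set and the remainder lie in $Y_0$. By Lemma~\ref{lem:matchmaker} there are perfect matchings between consecutive sets. Hence $A_0$ can be partitioned into paths that have at most $s_0$ vertices and have their ends in $Y_0$. By Lemma~\ref{lem:router}, the forest $F_0$ has an embedding onto $A_0\cup U_0$, where $U_0\subseteq R_0$ has size $u_0$.

Suppose that $1\le j\le J$ and that we have found $U_{j-1}\subseteq R_{j-1}$ of size $u_{j-1}$. By Lemma~\ref{lem:absorber}, the set $A_j\setminus U_{j-1}$ can be partitioned into paths that have at most $s_j$ vertices and have their ends in $Y_j$. By~\eqref{eq:sizes} we have $|F_j|-|A_j\setminus U_{j-1}|=u_j$, so (R4) holds. Lemma~\ref{lem:router} now embeds $F_j$ onto $(A_j\setminus U_{j-1})\cup U_j$, where $U_j\subseteq R_j$ has size $u_j$.

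After $F_J$ is embedded, the unused vertices of $G$ are exactly those of $Q\cup(R_J\setminus U_J)$. We embed the deferred vertices onto them, and this completes a copy of $T$.
\end{proof}

\section{Tree universality in expanders}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $A\ge2$. In each case we check that~\eqref{eq:growth} holds for some $a$ depending only on $A$. In case (a) this is immediate. In case (c) we have $\ell\le A$, and a ball of radius $r$ has at most $A^{r+1}$ vertices.

In case (b), let $q$ be the common length of the maximal bare paths. Suppressing the vertices of degree two gives a tree in which at least half of the vertices are leaves. Hence $\ell\le2q$, and so $q$ is at least an absolute positive constant times $\log^{100}(2\ell)$. A path of length $r$ meets at most $r/q+1$ vertices of degree at least three. So a ball of radius $r$ has at most $2(r+1)A^{r/q+1}$ vertices, and~\eqref{eq:growth} follows.
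\end{proof}

We also justify the remark on pathwidth made in the introduction. A tree of pathwidth $k\ge1$ contains a path whose removal leaves components of pathwidth less than $k$. A ball of radius $r$ meets this path in at most $2r+1$ vertices. By induction on $k$, if the maximum degree is at most $\Delta$ then such a ball has $O_{\Delta,k}(r^k)$ vertices. So Theorem~\ref{thm:main}(a) applies.

\section{Concluding remarks}\label{sec:conclusion}

For every $C$, an $(n,d,\lambda)$-graph with $d/\lambda$ sufficiently large is a $C$-expander; see~\cite{DMMPS}. Theorem~\ref{thm:main} therefore answers the question of Alon, Krivelevich and Sudakov~\cite{AKS} for the trees it covers, at every degree $d$.

We have not shown that, for each $\Delta$, some constant $C$ makes every $C$-expander contain all spanning trees of maximum degree at most $\Delta$. The trees left out by Theorem~\ref{thm:tech} have few leaves but contain balls of rapid growth. A typical example is a long path with irregular binary trees of many different depths attached at widely spaced vertices. The growth condition is used only through~\eqref{eq:fbounds}. Its main role is in Claim~\ref{cl:side}, where each halving of the weight requires a further concentrator and so enlarges the router by a factor polynomial in $L$. The covering lemma, the links and the absorbers need no assumption on the growth of $T$. So the general case would follow from a version of Lemma~\ref{lem:router} without the growth condition.

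\end{document}
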